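# Uniqueness of KdV Green solutions without decay, and sharp unconditional uniqueness for mKdV

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Green solution of KdV in $C_tH^{-1}_{\rm loc}(\mathbb R)$ is determined by its initial datum. No decay, periodicity or growth bound is assumed. This settles the uniqueness problems of Killip, Murphy and Vişan on the circle and for white noise on the line. The same method gives unconditional uniqueness for real mKdV, focusing or defocusing, in $H^{1/6}$ on the line and on the circle; this exponent is optimal. It also gives uniqueness of distributional solutions of KdV with quadratic growth and of defocusing mKdV with exponential growth.

## 1. Results

We consider real solutions of
$$q_t=-q_{xxx}+3(q^2)_x\quad\text{(KdV)},\qquad u_t=-u_{xxx}\pm2(u^3)_x\quad\text{(mKdV)}$$
on $I\times\mathbb R$, where $I$ is a compact interval containing $0$. The upper sign is defocusing. Functions on the circle $\mathbb T$ are regarded as periodic functions on $\mathbb R$. We write $\|f\|_{L^p_{\rm ul}}=\sup_y\|f\|_{L^p(y,y+1)}$.

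### Green solutions

The smooth KdV flow extends continuously to $H^{-1}(\mathbb T)$ [KT] and to $H^{-1}(\mathbb R)$ [KV]. Killip, Murphy and Vişan [KMV] constructed solutions with white noise data on the line. Since $q^2$ need not be defined at these regularities, they introduced Green solutions and asked whether they are unique, in both the deterministic and the random setting.

Ouyang [O] recently proved uniqueness in $C_tH^{-1}(\mathbb R)$. That proof rests on local smoothing, which fails on the circle and for white noise. On the circle, uniqueness was known in $C_tL^2$ [BIT, KMV]. The white noise problem was open.

The following definition contains all three settings. If $L_q=-\partial_x^2+q$ is in the limit point case at $\pm\infty$, let $g(x,E;q)$ be the diagonal of the kernel of $(L_q-E)^{-1}$.

**Definition.** Let $q\in C(I;H^{-1}_{\rm loc}(\mathbb R))$ be real. Suppose $L_{q(t)}$ is limit point for $t$ in a set $I_0\ni0$ of full measure. Let $\mathcal D=\mathbb C\setminus\mathbb R$; if these operators have a common lower bound $E_0$, we may take $\mathcal D=\mathbb C\setminus[E_0,\infty)$ instead. We call $q$ a *Green solution* if $h(t)=1/g(\cdot,E;q(t))$ satisfies
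$$h(t)-h(0)=\partial_x\int_0^t(2q+4E)\,h\,d\tau\qquad(t\in I_0)\tag{1.1}$$
for all $E$ in some set $S\subset\mathcal D$ that has an accumulation point in $\mathcal D$.

Lemma 2.1 shows that the integral makes sense. With $E=-\kappa^2$, (1.1) is the identity used in [KMV, (7.17)] and [O].

**Theorem A.** *Two Green solutions with the same initial datum coincide.*

The $H^{-1}$ flows on the circle and the line consist of Green solutions [KMV, §7]. The white noise solutions are almost surely Green solutions: apply [KMV, Corollary 7.4] to a convergent sequence of distinct spectral parameters. Hence:

**Corollary.** *For data in $H^{-1}(\mathbb T)$ or $H^{-1}(\mathbb R)$, the solution of [KT] or [KV] is the only Green solution, even among competitors that are not assumed periodic or decaying. For almost every white noise datum on the line, the solution of [KMV] is the only Green solution.*

### Distributional solutions

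For mKdV, unconditional uniqueness in $C_tH^s$ was known for $s>\frac14$ on the line (Kwon–Oh–Yoon [KOY]) and for $s\ge\frac13$ on the circle (Molinet–Pilod–Vento [MPV]). The embedding $H^s\subset L^3_{\rm loc}$, which gives the equation its meaning, holds exactly when $s\geq\frac16$.

For $s<\frac16$, Gismondi, Ma, Pathak and Radu [GMPR] constructed nonzero periodic solutions with zero data, in a generalized sense. They conjectured unconditional well-posedness in $H^s(\mathbb T)$ for all $s\ge\frac16$; this is the cubic case of their conjecture.

A distributional solution in $L^\infty(I;L^2_{\rm loc})$ has a representative that is weakly continuous in time. We always use this representative.

**Theorem B.** *Let $u_1,u_2\in L^3_{\rm loc}(I\times\mathbb R)$ be distributional solutions of the same mKdV equation. In the focusing case assume $u_j\in L^\infty(I;L^2_{\rm ul})$. In the defocusing case assume only $e^{-a|x|}u_j\in L^\infty(I;L^2)$ for some $a>0$. If $u_1(0)=u_2(0)$, then $u_1=u_2$.*

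Existence and continuous dependence are known [CKSTT, F], so we obtain:

**Corollary.** *Focusing and defocusing mKdV are unconditionally globally well-posed in $H^s(\mathbb R)$ and $H^s(\mathbb T)$ for every $s\ge\frac16$.*

Theorem B also covers all bounded solutions. It covers the infinite-volume Gibbs solutions of Forlano–Killip–Vişan [FKV] as well, since these are distributional solutions with $\langle x\rangle^{-1}u\in C_tL^2$.

For distributional solutions of KdV, uniqueness was known in $L^2(\mathbb R)$ [Z], in $L^2(\mathbb T)$ [BIT] and in $L^\infty(\mathbb R)$ (Chapouto–Killip–Vişan [CKV]). The next theorem contains all three results.

**Theorem C.** *Distributional solutions $q\in L^\infty(I;L^2_{\rm loc})$ of KdV are uniquely determined by $q(0)$ in the class defined by*
$$\sup_{t\in I}\int_J|q(t,x)|\,dx\le C_0R\tag{1.2}$$
*for some $C_0$, all $R\ge1$, and all intervals $J\subset[-R,R]$ of length $1/R$.*

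Condition (1.2) holds if $q\in L^\infty(I;L^2_{\rm ul})$, and also if $|q(t,x)|\le C(1+x^2)$.

### Method and credit

Put $V=2q+4E$. For smooth KdV solutions, the Lax evolution $\psi_t=V\psi_x-q_x\psi$ preserves solutions of $L_q\psi=E\psi$. This evolution is meaningless in $H^{-1}$. However, the quotient of two such solutions obeys the classical Schwarzian form of KdV,
$$\phi_t=V\phi_x,\tag{T}$$
and (T) does make sense.

We show that every solution in our classes carries a fundamental system that obeys (T), is entire of finite order in $E$, and preserves the Weyl solutions. We then compare two such systems by the Phragmén–Lindelöf principle.

This comparison follows Bennewitz's proof of the Borg–Marchenko theorem [B1]; see also [KST]. At our regularity the asymptotics contain an error factor $\exp o(|E|^{1/2})$, which defeats that proof. In the self-adjoint case we remove the error using positivity of the spectral measure, in the spirit of the Paley–Wiener argument of [B2]. In the focusing case we use unitarity.

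The evolution of Weyl functions has been used to prove uniqueness of bounded classical solutions, following Rybkin [R]; see [BDGL, LY] and, for NLS, [N]. The flux identity (3.3) appears in [O].

## 2. Preliminaries

Primes denote $x$-derivatives, and $\langle\cdot,\cdot\rangle$ is the bilinear pairing in $x$. We use throughout that $H^1_{\rm loc}$ is an algebra acting continuously on $H^{-1}_{\rm loc}$. The letter $\chi$ denotes a nonnegative test function of integral one.

### Weyl theory

Let $q=Q'$ with $Q\in L^2_{\rm loc}$. A function $\psi\in H^1_{\rm loc}$ solves $-\psi''+q\psi=E\psi$ if and only if $y=(\psi,\psi'-Q\psi)^T$ solves
$$y'=\begin{pmatrix}Q&1\\-Q^2-E&-Q\end{pmatrix}y.\tag{2.1}$$
Let $c$ and $s$ be the solutions with $y(0)=(1,0)^T$ and $y(0)=(0,1)^T$. They are entire in $E$ and bounded by $e^{C(1+|E|)}$, locally uniformly in $x$.

For real $q$ we use the following standard facts; see [EGNT] for distributional potentials.

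- An endpoint is limit point if, for some $E$, some solution is not square integrable there. If both endpoints are limit point, then $L_q$ is self-adjoint, and the compactly supported elements of its domain form a core.
- In that case, for nonreal $E$, there are unique *Weyl solutions* $\psi_\pm=c+m_\pm(E)s$ that are square integrable near $\pm\infty$. They satisfy
$$\operatorname{Im}(\psi_\pm'\overline{\psi_\pm})(x)=\operatorname{Im}E\int_x^{\pm\infty}|\psi_\pm|^2,\qquad g=\frac{\psi_+\psi_-}{m_--m_+}.\tag{2.2}$$
- The functions $\pm m_\pm$, $g(x,\cdot)$ and
$$\mathcal M=\frac1{m_--m_+}\begin{pmatrix}m_+m_-&\frac12(m_++m_-)\\ \frac12(m_++m_-)&1\end{pmatrix}$$
are Herglotz functions.
- If $L_q\ge E_0$, then $m_\pm$ extend holomorphically to $\mathbb C\setminus[E_0,\infty)$. There $\psi_\pm$ remain Weyl solutions, and neither $\psi_\pm(x)$ nor $m_--m_+$ vanishes.

Put $v_\pm=\psi_\pm'/\psi_\pm$ and $\Sigma=v_++v_-$. Then
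$$v_\pm'+v_\pm^2=q-E,\qquad h=1/g=v_--v_+,\qquad h'=-\Sigma h.\tag{2.3}$$
In particular $h$ determines $q$.

**Lemma 2.1.** *Let $q,I_0,\mathcal D$ be as in the Definition, and let $E\in\mathcal D$. Then $h:I_0\to H^1_{\rm loc}$ is continuous and has precompact range. If (1.1) holds, $h$ extends to a nowhere vanishing element of $C(I;H^1_{\rm loc})$.*

*Proof.* Choose a primitive $Q\in C(I;L^2_{\rm loc})$, so that $c,s\in C(I;H^1_{\rm loc})$. At $E=i$, (2.2) gives $\pm\operatorname{Im}m_\pm\ge c_0(1+|m_\pm|^2)$, with $c_0>0$ independent of $t$. By the Herglotz representation, the functions $m_\pm(t,\cdot)$ are locally uniformly bounded on $\mathcal D$.

Given $I_0\ni t_n\to t$, pass to a subsequence along which these functions converge. For $\operatorname{Im}E>0$, Fatou's lemma shows that the limiting solutions satisfy
$$\pm\operatorname{Im}(\psi_\pm'\overline{\psi_\pm})(x)\ge\operatorname{Im}E\,\Big|\int_x^{\pm\infty}|\psi_\pm|^2\Big|.$$
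So they are square integrable near $\pm\infty$, they have no zeros, and $m_-\ne m_+$. By conjugation and Hurwitz's theorem, the nonvanishing holds on all of $\mathcal D$.

Thus $h(t_n)$ converges in $H^1_{\rm loc}$ to a function without zeros, and this function is $h(t)$ if $t\in I_0$. Finally, (1.1) makes $h$ Lipschitz into $H^{-2}_{\rm loc}$, so the limit is unique for every $t\in I$. ∎

### Two elementary lemmas

Let $\mathcal X$ be the class of continuous functions $f(t,x)$ such that, locally, $f\in L^\infty_tH^1_x$ and $f_t\in L^\infty_tH^{-1}_x$.

**Lemma 2.2 (chain rule).** *If $f_1,\dots,f_n\in\mathcal X$ and $F$ is holomorphic near the range of $f=(f_1,\dots,f_n)$, then $F(f)\in\mathcal X$ and $\partial_tF(f)=\sum_k\partial_kF(f)\,\partial_tf_k$.*

*Proof.* The spatial mollifications $f^\epsilon$ are Lipschitz in $t$, so they obey the formula. They converge to $f$ locally uniformly. For almost every $t$ we have $\partial_kF(f^\epsilon)\to\partial_kF(f)$ in $H^1_{\rm loc}$ and $f_t^\epsilon\to f_t$ in $H^{-1}_{\rm loc}$, with uniform bounds. Pass to the limit. ∎

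All rays below start at the origin.

**Lemma 2.3.** *An entire function $F$ of finite order vanishes identically in either of the following cases.*

*(a) $F\to0$ along every nonreal ray.*

*(b) $\log_+|F(E)|=o(|E|^{1/2})$ along every nonreal ray, and $F(E)\to0$ as $E\to+\infty$.*

*Proof.* By Phragmén–Lindelöf, a function of finite order that is bounded on both sides of a sufficiently narrow sector is bounded inside it. With Liouville's theorem this gives (a).

For (b), let $\epsilon>0$. The function $F(k^2)e^{i\epsilon k}$ is bounded on the real axis and on each of a dense set of rays in the upper half-plane. It is therefore bounded in that half-plane, and hence bounded there by $\sup_{E\ge0}|F(E)|$. Letting $\epsilon\to0$ shows that $F$ is bounded, so $F=0$. ∎

### Lax frames

Let $q:I\to H^{-1}_{\rm loc}$ be bounded and measurable, possibly complex valued.

A *Lax frame at energy $E$* is a pair $\Phi=(\varphi,\theta)^T$, continuous on $I\times\mathbb R$ and bounded in $H^1_{\rm loc}$, with the two properties below. A *member* of the frame is a linear combination of $\varphi$ and $\theta$ with constant coefficients.

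1. For each $t$, both components solve $-\psi''+q(t)\psi=E\psi$, and $\varphi'\theta-\varphi\theta'=1$.
2. Each quotient $\phi=\tilde\psi/\psi$ of members satisfies (T) in distributions on $\{\psi\neq0\}$.

Here $\phi_x$ is a constant multiple of $\psi^{-2}\in H^1_{\rm loc}$, so (T) makes sense. By Lemma 2.2, it suffices to check (T) near each point for one nonconstant quotient.

Write $\Phi(t,\cdot,E)=T(t,E)(s,c)^T$, where $s,c$ belong to $q(t)$. An *entire frame* is a family of Lax frames, indexed by $E\in\mathbb C$, such that $T(0,E)=\mathbf 1$ and each $T(t,\cdot)$ is entire of finite order. When comparing two curves with the same datum, we use the same primitive $Q(0)$ for both.

For real $q$, an entire frame is a *Weyl frame* if it is real for real $E$ and the following holds for all $t$ in a set $I_0\ni0$ of full measure. The potential $q(t)$ is limit point, and for all nonreal $E$,
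$$\psi_\pm(t):=\theta(t)+m_\pm\varphi(t)\ \text{ is square integrable near }\pm\infty.\tag{2.4}$$
Here $m_\pm$ are the Weyl functions of the **initial** potential $q(0)$.

**Remark 2.4.** It suffices to check (2.4) on a set with an accumulation point in $\mathcal D$. Indeed, the Wronskian of $\psi_\pm(t)$ with the corresponding Weyl solution of $q(t)$ is holomorphic on $\mathcal D$ and symmetric under conjugation.

## 3. High energy asymptotics

In this section $E=-\kappa^2$ tends to infinity along a fixed nonreal ray, with $\operatorname{Re}\kappa>0$. Thus $\operatorname{Re}\kappa$ and $|\operatorname{Im}\kappa|$ are comparable to $|\kappa|$.

**Lemma 3.1.** *Let $K=[-n,n]$ with $n\geq1$. Suppose that one of the following holds.*

*(a) $q=a'+b$ is complex valued, with $\|a\|_{L^2_{\rm ul}}+\|b\|_{L^1_{\rm ul}}\le N$.*

*(b) $q=Q'$ is real and limit point, with $\|Q\|_{L^2(-n-2,n+2)}\le N$.*

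*There is a constant $C$, depending only on $N$, $n$ and the ray, such that the following holds for $|\kappa|\ge C$. There are solutions $\psi_\pm$ square integrable near $\pm\infty$. They are unique up to scalars and have no zeros. The functions $r_\pm=v_\pm\pm\kappa$ and $h=v_--v_+$ satisfy*
$$\|r_\pm\|_{L^2(K)}\le C,\qquad C^{-1}|\kappa|\le|h|\le C|\kappa|\ \text{ on }K.\tag{3.1}$$
*For each fixed $q$, $\|r_\pm\|_{L^2(K)}\to0$. In case (a), moreover, $r_\pm\in L^2_{\rm ul}$ and $\psi_\pm$ decays exponentially at $\pm\infty$.*

*Proof.* (a) The equation for $r_-$ is $r'+2\kappa r+r^2=q$. Let $\mathcal K$ be convolution with $e^{-2\kappa x}1_{x>0}$. We solve
$$r=(a-2\kappa\mathcal Ka)+\mathcal K(b-r^2).$$
The kernels of $2\kappa\mathcal K$ form an approximate identity with $L^1$ norm $|\kappa|/\operatorname{Re}\kappa$. So the first term is bounded in $L^2_{\rm ul}$ and tends to zero in $L^2_{\rm loc}$. Also $\|\mathcal K\|_{L^1_{\rm ul}\to L^2_{\rm ul}}\le C|\kappa|^{-1/2}$.

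For large $|\kappa|$, the contraction principle gives a solution $r_-$ in a fixed ball of $L^2_{\rm ul}$, and $r_-\to0$ in $L^2_{\rm loc}$. Reflection gives $r_+$. The solutions $\psi_\pm=\exp(\mp\kappa x+\int_0^xr_\pm)$ decay exponentially at $\pm\infty$ and grow exponentially at the other end. This gives existence and uniqueness.

Since $h'=-(r_++r_-)h$, we have $\max_K|h|\le C\min_K|h|$. Together with $\|h-2\kappa\|_{L^2(K)}\le C$, this gives the bounds on $h$.

(b) By symmetry it suffices to treat $\psi_+$ when $\operatorname{Im}E>0$, so that $\operatorname{Im}\kappa<0$. Apply (a) to the potential $(Q1_{[-n-2,n+2]})'$, obtaining $f_\pm$, $\tilde r_\pm$ and $\tilde h$. On $(-n-2,n+2)$ we have $\psi_+=\alpha f_++\beta f_-$, and so
$$v_+=\kappa+\tilde r_--\tilde h\,\frac{\alpha f_+}{\alpha f_++\beta f_-}.$$
By (2.2), $\operatorname{Im}v_+>0$ almost everywhere. On a subset of $(n+1,n+2)$ of positive measure we have $|\tilde r_-|\le C$. At almost every point of this subset, the last fraction must therefore have modulus at least $1/C$.

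Hence $\alpha\ne0$, and $z=\beta f_-/(\alpha f_+)$ satisfies $|z|\le C$ at some point of $(n+1,n+2)$. It follows that $|z|\le Ce^{-2\operatorname{Re}\kappa}$ on $K$. So $r_+-\tilde r_+=\tilde hz/(1+z)$ tends to zero uniformly on $K$. The bounds on $h$ follow as in (a). ∎

**Lemma 3.2.** *Let $q$ have an entire frame, and let $I_0\ni0$ have full measure. Suppose that either $q(t)$ satisfies (a) above with a common $N$, or $q(t)$ is real and limit point for $t\in I_0$. For large $E$ on the ray, suppose that $\psi_\pm$ are members of the frame with $\psi_\pm(0,0)=1$, and that $\psi_\pm(t)$ is square integrable near $\pm\infty$ for $t\in I_0$. Then, for all $t$ and $x$,*
$$\log|\psi_\pm(t,x)|=\mp\operatorname{Re}(\kappa x-4\kappa^3t)+o(|\kappa|).\tag{3.2}$$

*Proof.* Take $K$ containing $x$ and $\operatorname{supp}\chi$. The Wronskian of $\psi_\pm$ is constant, so $\psi_+\psi_-=h(0,0)/h$. By (3.1), $C^{-1}\le|\psi_+\psi_-|\le C$ on $I_0\times K$. By continuity the same holds on $I\times K$.

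Thus $\Theta=\log(\psi_-/\psi_+)$ has a continuous branch on $I\times K$ with $\Theta(0,0)=0$. It satisfies $\Theta_x=h$ and, by (T), $\Theta_t=Vh$.

From (2.3) we get $2q+2\kappa^2=\Sigma'+\frac12\Sigma^2+\frac12h^2$ and $\Sigma'h=-h''+\Sigma^2h$. Put $d=h-2\kappa=r_--r_+$, and note that $\Sigma=r_++r_-$. These identities give
$$Vh=-8\kappa^3-d''+\tfrac32h\Sigma^2+(2\kappa+\tfrac12h)d^2.\tag{3.3}$$
By Lemma 3.1, $|\kappa|^{-1}\langle Vh+8\kappa^3,\chi\rangle$ is uniformly bounded and tends to zero for each $t\in I_0$. Dominated convergence gives
$$\int\chi\,(\Theta(t)-\Theta(0))\,dx=-8\kappa^3t+o(|\kappa|).$$
Since $\|\Theta_x-2\kappa\|_{L^2(K)}\le C$, we obtain $\Theta(t,x)=2\kappa x-8\kappa^3t+o(|\kappa|)$. Combine this with the bounds on $\psi_+\psi_-$. ∎

## 4. Rigidity of Weyl frames

**Proposition 4.1.** *Let $q_1,q_2$ have Weyl frames $\Phi_1,\Phi_2$, and let $q_1(0)=q_2(0)$. Then, for almost every $t$,*
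$$\theta_1\varphi_2-\varphi_1\theta_2=0\quad\text{for all }x\text{ and }E,\tag{4.1}$$
*and $q_1(t)=q_2(t)$.*

*Proof.* Fix a time at which (2.4) holds for both curves, and suppress it from the notation. Let $x,y$ range over a compact interval $K$. Let $\varrho$ be the nonnegative matrix measure in the Herglotz representation of the matrix $\mathcal M$ of the common initial datum. Define
$$G(x,y;E)=\frac{\psi_{1,+}(x)\psi_{2,-}(y)}{m_--m_+}.$$
Expanding the products gives
$$g_j(x)=\Phi_j(x)^T\mathcal M\,\Phi_j(x),\qquad G=\Phi_1(x)^T\mathcal M\,\Phi_2(y)+\tfrac12\big[\theta_1(x)\varphi_2(y)-\varphi_1(x)\theta_2(y)\big].\tag{4.2}$$

*Step 1: the measure associated with $G$.* Let $\xi(E),\zeta(E)$ be entire vectors. Divided differences of entire functions are entire, so
$$\xi^T\mathcal M\zeta-\int_{|\lambda|<R}\frac{\xi(\lambda)^Td\varrho(\lambda)\,\zeta(\lambda)}{\lambda-E}\quad\text{extends holomorphically to }|E|<R.\tag{4.3}$$
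By Stieltjes inversion, the Herglotz measure of $g_j(x,\cdot)$ is therefore $\mu_{j,x}=\Phi_j(x)^T\varrho\,\Phi_j(x)$. By (3.1), for large $r$ and uniformly in $x\in K$,
$$\mu_{j,x}([-r,r])\le2r\operatorname{Im}g_j(x,ir)\le Cr^{1/2}.$$

The frames are real on the real axis and $\varrho\ge0$. By the Cauchy–Schwarz inequality, the measure $\nu=\Phi_1(x)^T\varrho\,\Phi_2(y)$ satisfies $|\nu|([-r,r])\le Cr^{1/2}$ for $r\ge1$. Hence $\widetilde G(E)=\int(\lambda-E)^{-1}d\nu(\lambda)$ converges, and $|\widetilde G|\le C(1+|E|)/|\operatorname{Im}E|$. On each nonreal ray,
$$|\widetilde G(E)|\le C|E|^{-1/2}\qquad(|E|\ge1),\tag{4.4}$$
with $C$ independent of $x,y\in K$.

*Step 2: $G=\widetilde G$ when $x>y$.* By (4.2) and (4.3), $D=G-\widetilde G$ is entire. Since $|\mathcal M|\le C(1+|E|^2)/|\operatorname{Im}E|$ and the frames have finite order, there is a $p$ such that
$$|\operatorname{Im}E|\,|D(E)|\le\exp\big(C(1+|E|)^p\big).$$
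On the circle $|E|=r$ we have $|E^2-r^2|=2r|\operatorname{Im}E|$. The maximum principle, applied to $(E^2-r^2)D(E)$, then shows that $D$ has finite order.

By Lemma 3.2, on every nonreal ray
$$|G(x,y;E)|=\exp\big(-(x-y)\operatorname{Re}\kappa+o(|\kappa|)\big),$$
because the terms $4\kappa^3t$ cancel and $|m_--m_+|$ is comparable to $|\kappa|$. So, if $x>y$, then $D\to0$ on every nonreal ray. Lemma 2.3(a) gives $D=0$.

*Step 3: the diagonal.* We now know that $G$ obeys the uniform bound (4.4) for $x>y$. Letting $y\uparrow x$ at fixed $E$ shows that $G(x,x;E)$ obeys it too, for $x$ in the interior of $K$. The same holds with the two curves exchanged. Therefore
$$\theta_1\varphi_2-\varphi_1\theta_2=\frac{\psi_{1,+}\psi_{2,-}-\psi_{2,+}\psi_{1,-}}{m_--m_+}\tag{4.5}$$
tends to zero on every nonreal ray. The left side is entire of finite order, so it vanishes by Lemma 2.3(a). Since $K$ was arbitrary, this proves (4.1).

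By (4.5), $\psi_{1,-}/\psi_{1,+}=\psi_{2,-}/\psi_{2,+}$. Taking logarithmic derivatives gives $h_1=h_2$. Then $q_1=q_2$ by (2.3). ∎

## 5. Proof of Theorem A

By Proposition 4.1 and continuity in time, it suffices to prove the following.

**Proposition 5.1.** *Every Green solution has a Weyl frame.*

*Proof.* We may assume that $S=\overline S$. Choose a real primitive $Q\in C(I;L^2_{\rm loc})$.

*Step 1: frames for $E\in S$.* Extend $h$ to $I$ by Lemma 2.1. Let $\Theta(t)$ be the primitive of $h(t)$ determined by
$$\Theta(0,0)=0,\qquad \frac d{dt}\int\chi\Theta\,dx=\langle Vh,\chi\rangle.$$
Then (1.1) gives $\Theta_t=Vh=V\Theta_x$. Put
$$\psi_\pm=(h(0,0)/h)^{1/2}e^{\mp\Theta/2},$$
using the continuous square root that equals $1$ at $(0,0)$.

By (2.3), $\psi_\pm'/\psi_\pm=v_\pm$ for $t\in I_0$. So $\psi_\pm(t)$ are multiples of the Weyl solutions at those times. By continuity they are solutions at all times. Their Wronskian is the constant $h(0,0)$, and their quotient $e^\Theta$ satisfies (T).

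Solving $\psi_\pm=\theta+m_\pm\varphi$ for $\Phi=(\varphi,\theta)^T$ therefore gives a Lax frame in $C(I;H^1_{\rm loc})$. It satisfies (2.4), $T(0,E)=\mathbf 1$ and $T(t,\bar E)=\overline{T(t,E)}$. It remains to continue this frame analytically in $E$.

*Step 2: a local normalization.* Fix $x_0\in\mathbb R$. Take $R$ so large that $S$ accumulates in $|E|<R$. Let $\epsilon$ be a small absolute constant, and choose $\delta\in(0,1]$ with
$$\delta^2R\le\epsilon,\qquad \delta\sup_t\|Q(t)\|^2_{L^2(x_0-1,x_0+1)}\le\epsilon^2.$$
Replace $Q$, $E$ and $\Phi$ by
$$\delta Q(\delta^3t,x_0+\delta x),\qquad \delta^2E,\qquad \delta^{-1/2}\Phi(\delta^3t,x_0+\delta x).$$
This preserves (T) and the Wronskian. Now $\|Q(t)\|_{L^2(-1,1)}\le\epsilon$, and the time interval has length $|I|\delta^{-3}$. The energy ranges over a disc $\mathbb D$ of radius at most $\epsilon$.

By (2.1), $c=1+O(\epsilon)$ in $H^1(-1,1)$. Hence
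$$f^0:=s/c=\int_0^xc^{-2}=x+O(\epsilon)\quad\text{in }H^2(-1,1).$$
As an $H^2$-valued function, $f^0$ is continuous in $(t,E)$ and holomorphic in $E$.

Let $SL_2(\mathbb C)$ act by Möbius maps. For $a\in\mathbb C^3$, the matrix
$$X(a)=\begin{pmatrix}a_1/2&a_0\\-a_2&-a_1/2\end{pmatrix}$$
generates the vector field $a_0+a_1z+a_2z^2$. Fix $\chi_0,\chi_1,\chi_2\in C_c^\infty(-1,1)$ with $\int\chi_jx^k\,dx=\delta_{jk}$ for $0\le j,k\le2$. The map
$$(\gamma,f)\mapsto\Big(\int\chi_j\,(\gamma\cdot f-x)\,dx\Big)_{j=0,1,2}$$
is holomorphic near $(\mathbf 1,x)\in SL_2(\mathbb C)\times H^2(-1,1)$. Its $\gamma$-derivative at that point is $X(a)\mapsto a$.

The implicit function theorem therefore provides $\gamma(t,E)=\mathbf 1+O(\epsilon)$, continuous in $(t,E)$ and holomorphic in $E$, such that $f=\gamma\cdot f^0$ satisfies
$$\int\chi_j(f-x)\,dx=0\qquad(j=0,1,2).\tag{5.1}$$
We have $f=x+O(\epsilon)$ in $H^2$, so the matrix $N_{jk}=\int\chi_jf^k\,dx$ is close to the identity. Define
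$$a(t,E)=-N^{-1}\big(\langle Vf_x,\chi_j\rangle\big)_{j=0,1,2}.\tag{5.2}$$
This vector is continuous in $t$, holomorphic in $E\in\mathbb D$, and bounded by an absolute constant.

*Step 3: the equation for $f$.* We claim that, for $|x|<1$ and all $E\in\mathbb D$,
$$f_t=Vf_x+a_0+a_1f+a_2f^2.\tag{5.3}$$
First let $E\in\mathbb D$ lie in the rescaled set $S$. Define a continuous path $\sigma(t)\in SL_2(\mathbb C)$ by
$$\gamma\,(s,c)^T=\sigma\,\Phi.\tag{5.4}$$
Fix an interior time $t_0$. For $\tau\in SL_2(\mathbb C)$, let $\phi_\tau$ be the quotient of the first component of $\tau\Phi$ by the second. It is finite on $[-1,1]$ when $(t,\tau)$ is near $(t_0,\sigma(t_0))$.

By (T), the map
$$(t,\tau)\mapsto\Big(\int\chi_j\,(\phi_\tau(t)-x)\,dx\Big)_{j=0,1,2}$$
is $C^1$ near this point. Its $\tau$-derivative there is the invertible matrix $N$. By (5.1), the map vanishes along $\tau=\sigma(t)$. The implicit function theorem shows that $\sigma$ is $C^1$.

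Write $\dot\sigma\sigma^{-1}=X(b)$ and $\phi=\phi_{\sigma(t_0)}$. Then $f=\sigma(t)\sigma(t_0)^{-1}\cdot\phi$, and Lemma 2.2 gives, near $t_0$,
$$f_t-Vf_x=\frac{f_x}{\phi_x}(\phi_t-V\phi_x)+b_0+b_1f+b_2f^2.\tag{5.5}$$
The first term on the right vanishes. Testing against $\chi_j$ and using (5.1) gives $b=a$. This proves (5.3) for these values of $E$.

Both sides of (5.3), paired with a spacetime test function, are holomorphic in $E\in\mathbb D$. The identity theorem proves the claim.

*Step 4: continuation and growth.* At $t=0$ the pair $\Phi$ is entire in $E$, so (5.4) defines $\sigma(0,E)$ holomorphically on $\mathbb D$. Solve $\dot\sigma=X(a)\sigma$ with this initial value. Then use (5.4) to define $\Phi(t,x,E)$ for all $x\in\mathbb R$ and $E\in\mathbb D$.

This is a holomorphic extension of the frames of Step 1. By (5.3), $f\in\mathcal X$. So (5.5) is again valid, now with $b=a$, and it shows that (T) holds for $|x|<1$.

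Undo the scaling. We have extended $T(t,\cdot)$ holomorphically to $|E|<R$, with (T) valid near $x_0$. By the identity theorem, the extension does not depend on $x_0$ or $R$. Thus $T(t,\cdot)$ is entire, and $\Phi$ is a Lax frame on all of $I\times\mathbb R$ for every $E$. The conjugation symmetry persists as well.

Finally, take $x_0=0$ and $\delta=(\epsilon/R)^{1/2}$, which is allowed for large $R$. Put $\Delta=\operatorname{diag}(\delta^{1/2},\delta^{-1/2})$. Then $T=\sigma^{-1}\gamma\Delta^{-1}$ and $\sigma(0)=\gamma(0)\Delta^{-1}$. Since $a$ is bounded, Gronwall's inequality gives
$$\sup_{|E|<R}|T(t,E)|\le C\delta^{-1}e^{C|I|\delta^{-3}}\le e^{C'R^{3/2}}.$$
So $\Phi$ is an entire frame. By Remark 2.4 it is a Weyl frame. ∎

## 6. Frames from the zero curvature equation

The next two lemmas construct Weyl frames for distributional solutions.

**Lemma 6.1.** *Let $A,B$ be trace-free $2\times2$ matrices, polynomial in $E$. Suppose that the coefficients of $A$ are continuous on $I\times\mathbb R$ and lie in $L^\infty(I;H^1_{\rm loc})$, and that those of $B$ lie in $L^\infty(I;H^{-1}_{\rm loc})$. Assume that, in distributions,*
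$$A_t-B_x+[A,B]=0.\tag{6.1}$$
*Then there is a unique matrix $Y\in\mathcal X$ with $Y_x=AY$, $Y_t=BY$ and $Y(0,0)=\mathbf 1$. It has determinant one and is entire in $E$. Moreover*
$$|Y(t,0,E)|\le\exp\big(C(1+|E|)^p\big),\tag{6.2}$$
*where $C$ and $p$ depend only on $|I|$, the degrees, and the norms of the coefficients on $I\times(-1,1)$.*

*Proof.* By Lemma 2.2, $\det Y$ is constant for any solution, and $Y_1^{-1}Y_2$ is constant for any two solutions. So it suffices to construct $Y$ for $|E|<R$, with $R\ge1$ arbitrary.

Put $\delta^{-1}=10(1+\sup|A|)$, where the supremum is over $t\in I$, $|x|\le1$ and $|E|<R$. Rescale $\chi$ so that it is supported in $(-\delta,\delta)$. The solution $Z^0$ of $Z^0_x=AZ^0$ with $Z^0(t,0)=\mathbf 1$ satisfies $|\int\chi Z^0-\mathbf 1|\le\frac12$. Put
$$Z=Z^0\Big(\int\chi Z^0\,dx\Big)^{-1},\qquad P(t)=-\langle BZ,\chi\rangle.$$
Both are holomorphic in $E$. Also $\int\chi Z=\mathbf 1$, and $|P|$ is bounded by a constant times a fixed power of $R$. We claim that
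$$Z_t=BZ+ZP.$$

Mollify $A$ and $B$ in $x$, and construct $Z^\epsilon$ from $A^\epsilon$ in the same way. By (6.1), $A^\epsilon$ and hence $Z^\epsilon$ are Lipschitz in $t$. Both $Z^\epsilon\to Z$ and $Z^\epsilon_x\to Z_x$ locally uniformly.

Set $P^\epsilon=(Z^\epsilon)^{-1}(Z^\epsilon_t-B^\epsilon Z^\epsilon)$. Differentiating in $x$ and using (6.1), we get
$$\partial_xP^\epsilon=(Z^\epsilon)^{-1}\big([A^\epsilon,B^\epsilon]-[A,B]^\epsilon\big)Z^\epsilon\longrightarrow0\quad\text{in }L^1(I;H^{-1}_{\rm loc}).$$
Hence $P^\epsilon-\int\chi P^\epsilon\to0$ in $L^1(I;L^2_{\rm loc})$. On the other hand, $\int\chi Z^\epsilon=\mathbf 1$ gives
$$\int\chi Z^\epsilon P^\epsilon\,dx=-\int\chi B^\epsilon Z^\epsilon\,dx\longrightarrow P\quad\text{in }L^1(I).$$
Together these show that $P^\epsilon\to P$ in $L^1(I;L^2_{\rm loc})$, which proves the claim.

Now take $Y=ZU$, where $\dot U=-PU$ and $U(0)=Z(0,0)^{-1}$. Gronwall's inequality gives (6.2). ∎

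If $B_{12}=VA_{12}$, then quotients of linear combinations of $Y_{11}$ and $Y_{12}$ satisfy (T). Indeed, for two vector solutions $y,\tilde y$, the quotient $\phi=\tilde y_1/y_1$ has
$$(\phi_x,\phi_t)=\det(y,\tilde y)\,y_1^{-2}\,(A_{12},B_{12}).\tag{6.3}$$

**Lemma 6.2 (no flux from infinity).** *Let $q$ be real, with a Lax frame at energy $E$. Suppose that for each $t_0\in I$ there are a relatively open interval $J\ni t_0$ and a member $\psi$ such that, uniformly in $t\in J$, as $y\to+\infty$,*
$$|\psi(t,y)|^{-2}=O(y^{-2}),\qquad \langle V\psi^{-2},\chi(\cdot-y)\rangle\to0.\tag{6.4}$$
*Then every $q(t)$ is limit point at $+\infty$. Suppose also that each $q(t)$ has a nonzero solution at energy $E$ that is square integrable near $+\infty$. Then a member that is square integrable near $+\infty$ at one time is so at all times.*

*Proof.* The first assertion holds because $|\psi|\to\infty$.

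For a member $\tilde\psi$, the quotient $\phi=\tilde\psi/\psi$ satisfies $\phi_x=k\psi^{-2}$ and $\phi_t=kV\psi^{-2}$ for large $x$, where $k$ is a constant. By (6.4), the limit $\ell(\tilde\psi)=\lim_{x\to\infty}\phi(t,x)$ exists and does not depend on $t\in J$.

The linear functional $\ell$ is nonzero, since $\ell(\psi)=1$. It annihilates every member that is square integrable near $+\infty$ at some time in $J$. So for each $t\in J$, the line of members that are square integrable near $+\infty$ at time $t$ equals $\ker\ell$. This line is locally constant in $t$, hence constant. ∎

The symmetry $(t,x)\mapsto(-t,-x)$ gives the same statement at $-\infty$.

## 7. Proof of Theorem B

Put $w=u$ in the defocusing case and $w=iu$ in the focusing case. In both cases $w_t+w_{xxx}=2(w^3)_x$. Let $q=w'+w^2$ be the Miura transform, with primitive $Q=w+\int_0^xw^2$.

### The entire frame

Let $W(t)$ be the primitive of $w(t)$ determined by
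$$W(0,0)=0,\qquad\frac d{dt}\int\chi W\,dx=\int(2\chi w^3-\chi''w)\,dx.$$
Then $W$ is continuous, lies in $L^\infty(I;H^1_{\rm loc})$, and satisfies $W_t+W_{xxx}=2w^3$. We claim that $p_\pm=e^{\pm2W}$ obey
$$\partial_tp_\pm=\partial_xj_\pm,\qquad j_\pm:=-p_\pm''+6w^2p_\pm=2(w^2\mp w')p_\pm.\tag{7.1}$$
Indeed, mollify $W$ in $x$ and put $p=e^{\pm2W^\epsilon}$. Direct differentiation gives
$$p_t+p_{xxx}-6\big((w^\epsilon)^2p\big)_x=\pm4p\,\big[(w^3)^\epsilon-(w^\epsilon)^3\big].$$
The right side tends to zero in $L^1_{\rm loc}$ because $w\in L^3_{\rm loc}$. This proves (7.1).

Define
$$A=\begin{pmatrix}0&p_-\\-Ep_+&0\end{pmatrix},\qquad B=\begin{pmatrix}4Ew&j_-+4Ep_-\\-E(j_++4Ep_+)&-4Ew\end{pmatrix}.$$
These satisfy (6.1). The off-diagonal entries follow from (7.1) and $p_\pm'=\pm2wp_\pm$. The diagonal entries follow from $p_+j_--p_-j_+=4w'$.

Let $Y$ be given by Lemma 6.1. If $y_x=Ay$, then $\psi=e^Wy_1$ satisfies $\psi'-w\psi=e^{-W}y_2$, and so
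$$-\psi''+q\psi=-(\partial_x+w)(\partial_x-w)\psi=E\psi.$$
Also $B_{12}=VA_{12}$. By (6.2) and (6.3),
$$\Phi=e^W(Y_{12},Y_{11})^T$$
is an entire frame for $q$.

At $E=0$ we have $Y_{11}=Y_{22}=1$, so $\partial_x(\varphi/\theta)=e^{-2W}$. Consequently, **if (4.1) holds at time $t$ for the frames of $u_1$ and $u_2$, then $u_1(t)=u_2(t)$.** It remains to prove (4.1) for almost every $t$.

### The defocusing case

The frame is real for real $E$. By Proposition 4.1, it suffices to show that it is a Weyl frame. By hypothesis there is $b>0$ such that $\sup_t\int_{-x}^xu^2\le Ce^{bx}$ for $x\ge0$. Take $E=-\kappa^2$ with real $\kappa>2b$.

For a member $\psi$, put $\omega=(\psi'-u\psi)/\kappa$. This function is continuous in $(t,x)$, and
$$\psi'=u\psi+\kappa\omega,\qquad\omega'=-u\omega+\kappa\psi.$$
Given $t_0$, choose the real member with $\psi=\omega=1$ at $(t_0,0)$. For $t$ near $t_0$, both functions lie in $[\frac12,2]$ at $x=0$. The system then keeps them positive for $x\ge0$.

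With $z=\omega/\psi$ we have
$$(\psi\omega)'=\kappa(\psi^2+\omega^2)\ge2\kappa\psi\omega,\qquad z'=\kappa-2uz-\kappa z^2\le\kappa+u^2/\kappa.$$
Hence $0<z\le Ce^{bx}$ and $\psi^{-2}=z/(\psi\omega)\le Ce^{(b-2\kappa)x}$.

Put $v=\psi'/\psi=u+\kappa z$. The Riccati equation $v'+v^2=q-E$ gives
$$V\psi^{-2}=-(\psi^{-2})''+6(v^2+E)\psi^{-2}.$$
Therefore $|\langle V\psi^{-2},\chi(\cdot-y)\rangle|\le Ce^{(3b-2\kappa)y}\to0$, and (6.4) holds. The same argument applies at $-\infty$, using the solution $-u(-t,-x)$.

So every $q(t)$ is limit point. Moreover $L_{q(t)}\ge0$, since its quadratic form is $\|f'-uf\|_2^2$ on compactly supported functions. Thus Weyl solutions exist at $E=-\kappa^2$. Lemma 6.2 now gives (2.4) for all $\kappa>2b$, and Remark 2.4 completes the proof in this case.

### The focusing case

Now $W$ is purely imaginary, so $|p_\pm|=1$. Fix $t$ and $x$, and put $F(E)=\theta_1\varphi_2-\varphi_1\theta_2$. This function is entire of finite order. We verify the two hypotheses of Lemma 2.3(b).

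*The positive axis.* Let $E>0$ and $D=\operatorname{diag}(E,1)$. We have $\bar w=-w$, $\bar p_-=p_+$ and $\bar j_-=j_+$. So $DA$ and $DB$ are skew-Hermitian, and Lemma 2.2 gives $Y^*DY=D$. Thus $|\theta_j|\le1$ and $|\varphi_j|\le E^{-1/2}$. Hence $|F(E)|\le2E^{-1/2}$.

*Nonreal rays.* The potentials $q(t)$ satisfy Lemma 3.1(a) with a common $N$. For large $E$ on a nonreal ray, let $\psi_\pm=\theta+m_\pm\varphi$ be the members that decay at $\pm\infty$ at time zero. The numbers $m_\pm$ depend only on the initial datum. The corresponding vectors
$$y_\pm=\big(e^{-W}\psi_\pm,\ e^W(\psi_\pm'-w\psi_\pm)\big)^T$$
are square integrable near $\pm\infty$ at time zero.

The norms of the coefficients of $A$ and $B$ on $I\times(x_0-1,x_0+1)$ are bounded independently of $x_0$. Applying (6.2) to the translated system shows that, at fixed $E$, the matrix $Y(t,x_0)Y(0,x_0)^{-1}$ is bounded uniformly in $t$ and $x_0$. This matrix maps $y_\pm(0,x_0)$ to $y_\pm(t,x_0)$. Hence $\psi_\pm(t)$ is square integrable near $\pm\infty$ for every $t$.

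Lemma 3.2 therefore applies to both solutions. With the algebraic identity (4.5), it gives $\log_+|F(E)|=o(|E|^{1/2})$ on the ray.

By Lemma 2.3(b), $F=0$. This is (4.1). ∎

## 8. Proof of Theorem C

By Proposition 4.1, it suffices to construct a Weyl frame.

### The entire frame

Let $Q(t)$ be the primitive of $q(t)$ determined by $Q(0,0)=0$ and $\frac d{dt}\int\chi Q=\int(3\chi q^2-\chi''q)$. Then $Q$ is continuous, lies in $L^\infty(I;H^1_{\rm loc})$, and satisfies $Q_t+q''=3q^2$. Let $A$ be the matrix in (2.1), and put
$$B=\begin{pmatrix}VQ-q'&V\\ V(q-E-Q^2)-3q^2+2Qq'&q'-VQ\end{pmatrix}.$$
For any $Q$ that is smooth in $x$ and Lipschitz in $t$, direct calculation gives
$$A_t-B_x+[A,B]=(Q_t+q''-3q^2)\begin{pmatrix}1&0\\-2Q&-1\end{pmatrix}.$$
Apply this to the mollification $Q^\epsilon$. The scalar factor becomes $3[(q^2)^\epsilon-(q^\epsilon)^2]$, which tends to zero in $L^1_{\rm loc}$. For each $t$, the matrices built from $Q^\epsilon$ converge to $A$ in $H^1_{\rm loc}$ and to $B$ in $H^{-1}_{\rm loc}$, with uniform bounds.

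So (6.1) holds. By Lemma 6.1 and (6.3), $\Phi=(Y_{12},Y_{11})^T$ is an entire frame, and it is real for real $E$.

### The Weyl property

We verify (6.4) for $E=i\eta$ with $\eta\ge1$ large. For a member $\psi$, put $n=-\operatorname{Im}(\psi'\bar\psi)$. This function is continuous in $(t,x)$, and $n'=\eta|\psi|^2$. Given $t_0$, choose a member with $n(t,0)\ge1$ for $t$ near $t_0$.

Let $R$ be a large power of two, let $x\in[R,2R]$, and put $\delta=1/(kR)$ with an integer $k\geq6$. By (1.2),
$$\delta\int_{x-\delta}^{x+\delta}|q-E|\le\frac{3C_0}k+2\eta\delta^2.$$
Fix $k$ large in terms of $C_0$, and take $R\ge R_0(\eta)$, so that the right side is small. The Volterra equation then shows that, on $[x-\delta,x+\delta]$, the function $\psi$ differs from its tangent line at $x$ by a small multiple of $|\psi(x)|+\delta|\psi'(x)|$. Therefore, for either sign and with an absolute constant,
$$|\psi(x)|^2+\delta^2|\psi'(x)|^2\le\frac C\delta\Big|\int_x^{x\pm\delta}|\psi|^2\Big|.\tag{8.1}$$

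Since $n\le|\psi||\psi'|$, the upper sign in (8.1) gives $n(x+\delta)\ge(1+c_1\eta\delta^2)\,n(x)$, with $c_1>0$ absolute. After $R/\delta$ steps we get
$$n(2R)\ge(1+c_1\eta/k)\,n(R).$$
If $\eta$ is so large that $1+c_1\eta/k\ge2^6$, it follows that $n(x)\ge x^6/C$ for large $x$, uniformly for $t$ near $t_0$.

The lower sign in (8.1) gives $|\psi'(x)|^2\le Cx^3n(x)$. Thus
$$|\psi|^{-2}\le|\psi'|^2/n^2\le Cx^{-3}.$$
By (1.2), $\int|V|\,\chi(\cdot-y)\,dx\le Cy^2$ for large $y$. So (6.4) holds.

The same argument applies at $-\infty$. Lemma 6.2 gives (2.4) for $E=i\eta$ and all large $\eta$. By Remark 2.4, $\Phi$ is a Weyl frame. ∎

## References

[BIT] A. Babin, A. Ilyin, E. Titi, *On the regularization mechanism for the periodic Korteweg–de Vries equation*, Comm. Pure Appl. Math. 64 (2011).

[B1] C. Bennewitz, *A proof of the local Borg–Marchenko theorem*, Comm. Math. Phys. 218 (2001).

[B2] C. Bennewitz, *A Paley–Wiener theorem with applications to inverse spectral theory*, Contemp. Math. 327 (2003).

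[BDGL] I. Binder, D. Damanik, M. Goldstein, M. Lukić, *Almost periodicity in time of solutions of the KdV equation*, Duke Math. J. 167 (2018).

[CKV] A. Chapouto, R. Killip, M. Vişan, *Bounded solutions of KdV: uniqueness and the loss of almost periodicity*, Duke Math. J. 173 (2024).

[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Sharp global well-posedness for KdV and modified KdV on $\mathbb R$ and $\mathbb T$*, J. Amer. Math. Soc. 16 (2003).

[EGNT] J. Eckhardt, F. Gesztesy, R. Nichols, G. Teschl, *Weyl–Titchmarsh theory for Sturm–Liouville operators with distributional potentials*, Opuscula Math. 33 (2013).

[F] J. Forlano, *A remark on the well-posedness of the modified KdV equation in $L^2$*, 2022.

[FKV] J. Forlano, R. Killip, M. Vişan, *Invariant measures for mKdV and KdV in infinite volume*, arXiv:2401.04292.

[GMPR] N. Gismondi, K. Ma, M. Pathak, A. F. Radu, *Non-unique solutions to the periodic gKdV equation*, arXiv:2606.06916.

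[KT] T. Kappeler, P. Topalov, *Global wellposedness of KdV in $H^{-1}(\mathbb T,\mathbb R)$*, Duke Math. J. 135 (2006).

[KMV] R. Killip, J. Murphy, M. Vişan, *Invariance of white noise for KdV on the line*, Invent. Math. 222 (2020).

[KV] R. Killip, M. Vişan, *KdV is well-posed in $H^{-1}$*, Ann. of Math. 190 (2019).

[KST] A. Kostenko, A. Sakhnovich, G. Teschl, *Weyl–Titchmarsh theory for Schrödinger operators with strongly singular potentials*, arXiv:1007.0136.

[KOY] S. Kwon, T. Oh, H. Yoon, *Normal form approach to unconditional well-posedness of nonlinear dispersive PDEs on the real line*, Ann. Fac. Sci. Toulouse Math. 29 (2020).

[LY] M. Lukić, G. Young, *Uniqueness of solutions of the KdV-hierarchy via Dubrovin-type flows*, arXiv:1910.10237.

[MPV] L. Molinet, D. Pilod, S. Vento, *On unconditional well-posedness for the periodic modified Korteweg–de Vries equation*, J. Math. Soc. Japan 71 (2019).

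[N] *Global flows for the cubic nonlinear Schrödinger equation without decay assumptions*, arXiv:2609.23324.

[O] Z. Ouyang, *Unconditional uniqueness of KdV and mKdV Green solutions at low regularity*, arXiv:2611.09885.

[R] A. Rybkin, *On the evolution of a reflection coefficient under the Korteweg–de Vries flow*, J. Math. Phys. 49 (2008).

[Z] Y. Zhou, *Uniqueness of weak solution of the KdV equation*, Int. Math. Res. Not. (1997).
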